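\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lmm}[thm]{Lemma}
\newtheorem{prp}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{dfn}{Definition}
\newcommand{\Z}{\mathbb Z}
\newcommand{\EE}{\mathbb E}
\newcommand{\PP}{\mathbb P}
\newcommand{\ind}[1]{\mathbf 1\{#1\}}
\newcommand{\eps}{\epsilon}
\newcommand{\cR}{\mathcal R}
\newcommand{\Cov}{\operatorname{Cov}}
\newcommand{\HA}{\mathrm A}
\newcommand{\HB}{\mathrm B}

\title{Superdiffusivity and the critical point of the self-avoiding walk\\ with fading memory in dimensions $d\le3$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We study the nearest-neighbour weakly self-avoiding walk on $\Z^d$, $d\le3$, in which a loop of length $r$ is penalised by the factor $\exp(-\beta r^{-\alpha})$. For small $\beta$, this walk is known to be diffusive when $\alpha>(4-d)/2$. We prove that the threshold is sharp and find the exact exponent beyond it. For $\alpha$ slightly below $(4-d)/2$, the root-mean-square displacement after $n$ steps is comparable to $n^{(2-\alpha)/d}$. At the threshold it is asymptotic to an explicit multiple of $n^{1/2}(\log n)^{1/d}$, and the scaling limit is Brownian motion. We also show that the critical point of the memory-$\tau$ version converges at the non-mean-field rates $\tau^{-1}$ and $(\tau\log\tau)^{-1}$, respectively. The proof is an induction on the length of the memory, based on a lace expansion for two copies of the walk.
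\end{abstract}

\section{Introduction}
A self-repelling walk that remembers only its last $\tau$ steps is a finite-range Markov model. One would like to understand the walk with unlimited memory by letting $\tau$ grow. Above the upper critical dimension, the lace expansion makes this possible, because long loops have a summable effect. Below it, every scale contributes and the walk is expected to swell, with an exponent $\nu>1/2$.

In this paper we follow the growth of the memory through all scales for a nearest-neighbour model that lies below its upper critical dimension, and we obtain $\nu$ exactly.

\subsection{Motivation and known results}
Let $\omega$ be simple random walk on $\Z^d$ started at the origin, with expectation $E$. For $\beta>0$, $\alpha\ge0$ and $1\le\tau\le\infty$, set
\begin{equation}
H_n^\tau=\beta\sum_{\substack{0\le s<t\le n\\ t-s\le\tau}}\frac{\ind{\omega(s)=\omega(t)}}{(t-s)^{\alpha}},\qquad c_n^\tau=E\,e^{-H_n^\tau}.
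\end{equation}
We drop the index $\tau$ when it is infinite. Let $\PP_n$ be the law with density $e^{-H_n}/c_n$, and let
\begin{equation}
R_n^2=\EE_n|\omega(n)|^2 .
\end{equation}
By submultiplicativity, $\mu_\tau=\lim_n(c_n^\tau)^{1/n}$ exists and $\mu\le\mu_\tau\le c_\tau^{1/\tau}$. Hence the critical points $p_c^\tau=1/\mu_\tau$ increase to $p_c=1/\mu$.

The case $\alpha=0$ is the usual weakly self-avoiding walk, and $\beta=\infty$ gives the self-avoiding and memory-$\tau$ walks. Kesten \cite{k64} bounded $p_c-p_c^\tau$ for the latter when $d$ is large compared with $\tau$. Madras and Slade \cite[Lemma~6.8.6]{ms93} gave a power-law bound for spread-out models in $d>4$. For these models Kawamoto \cite{k23} found the true order $\tau^{-(d-2)/2}$, with its amplitude to leading order in the range of the steps. The last section of \cite{k23} proposes an extension to the model above, in its diffusive regime. In all these results the gap is governed by the random-walk probability of a long loop.

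The model with $\alpha>0$ was introduced by Caracciolo, Parisi and Pelissetto \cite{cpp94}; see also \cite[Chapter~5]{dh09}. Using the lace expansion, van der Hofstad, den Hollander and Slade \cite{hhs98} proved that for small $\beta$ it is diffusive if $d>4$, or if $d\le4$ and $\alpha>(4-d)/2$. Kennedy \cite{k94} proved that it is ballistic if $d=1$, $\alpha<1$ and $\beta$ is large. Below the diffusive threshold, the Gaussian variational method of des Cloizeaux \cite{dc70}, applied to this model in \cite{cpp94}, leads to the prediction
\begin{equation}\label{eq:nu}
R_n\approx n^\nu,\qquad \nu=\frac{2-\alpha}{d},
\end{equation}
as long as this value is smaller than the exponent of the self-avoiding walk. The prediction says that the energy $\beta n^{2-\alpha}R_n^{-d}$ of the loops of length about $n$ neither grows nor decays. To our knowledge, \eqref{eq:nu} has not been proved for any $\nu\in(1/2,1)$, and the threshold has not been shown to be sharp.

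Few exponents beyond mean-field theory are known for related models. The renormalisation group gives logarithmic corrections for the continuous-time weakly self-avoiding walk on $\Z^4$ \cite{bbs15}. It also gives a first-order estimate of the susceptibility exponent for long-range steps just below the upper critical dimension \cite{s18}. On the honeycomb lattice, the exponent $3/4$ is the subject of the recent preprint \cite{oa26}. We know of no earlier determination of an exponent $\nu\in(1/2,1)$ for a polymer measure with contact repulsion on $\Z^3$.

\subsection{Main result}
From now on $d\in\{1,2,3\}$ and
\begin{equation}
\alpha=\frac{4-d}2-\eps,\qquad \nu=\frac{2-\alpha}d=\frac12+\frac\eps d,\qquad \kappa=\frac d2\Big(\frac d{2\pi}\Big)^{d/2},
\end{equation}
with $\eps\ge0$. Define
\begin{equation}
y_n=1+\kappa\beta\int_1^n t^{\eps-1}\,dt,\qquad \rho_n=n^{1/2}y_n^{1/d}.
\end{equation}
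We write $\cR(n)$ for any remainder with $\limsup_{n\to\infty}|\cR(n)|\le\varrho(\eps)$, where $\varrho\le1/2$ is a function depending only on $d$, with $\varrho(0)=\varrho(0+)=0$.

\begin{thm}\label{thm:main}
There is $\beta_0>0$ such that the following holds for $0<\beta\le\beta_0$ and $0\le\eps\le\beta_0$. For all $n\ge1$ we have $\frac12\rho_n\le R_n\le\frac32\rho_n$. Moreover:
\begin{itemize}
\item[(a)] If $\eps>0$, then
\begin{equation}
R_n^2=\Big(\frac{\kappa\beta}\eps\Big)^{2/d}n^{2\nu}\,[1+\cR(n)].
\end{equation}
\item[(b)] If $\eps=0$, then $R_n^2\sim n(\kappa\beta\log n)^{2/d}$. Under $\PP_n$, the linearly interpolated path $(\omega(nt)/R_n)_{0\le t\le1}$ converges weakly to Brownian motion with covariance $t/d$ times the identity.
\end{itemize}
\end{thm}

\begin{thm}\label{thm:gap}
Let $\beta$ and $\eps$ be as in Theorem~\ref{thm:main}.
\begin{itemize}
\item[(a)] If $\eps>0$, then
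\begin{equation}
\frac{p_c-p_c^\tau}{p_c}=\frac{2\nu-1}\tau\,[1+\cR(\tau)],\qquad c_n=\mu^n n^{(2\nu-1)[1+\cR(n)]}.
\end{equation}
\item[(b)] If $\eps=0$, then
\begin{equation}
\frac{p_c-p_c^\tau}{p_c}\sim\frac2{d\,\tau\log\tau},\qquad c_n=\mu^n(\log n)^{2/d+o(1)}.
\end{equation}
\end{itemize}
\end{thm}

Thus \eqref{eq:nu} holds up to constants, with no error in the exponent, for an interval of values of $\alpha$. The random-walk calculation that is correct in \cite{k23} would suggest a gap of order $\beta\tau^{-1+\eps}$. Theorem~\ref{thm:gap} shows instead that the exponent stays at $-1$ and that the leading amplitude does not depend on $\beta$.

\medskip
\noindent{\bf Notation.}
\begin{itemize}
\item The constants $C,c$ depend only on $d$, and $C_M$ may also depend on $M$. We take $\beta_0$ small enough wherever this is needed.
\item We set $v_n=R_n^2/n$ and $Y_n=v_n^{d/2}$, and
\begin{equation}
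\lambda_n=\beta n^{2-\alpha}\rho_n^{-d}=\beta n^\eps/y_n,\qquad \theta_n=\lambda_n+\eps+1/n.
\end{equation}
Estimates stated as $\theta_n\to0$ are uniform in all other parameters.
\item We have $n\partial_n\log y_n=\kappa\lambda_n$ and $n\partial_n\log\lambda_n=\eps-\kappa\lambda_n$. So $\lambda_n$ moves monotonically from $\beta$ towards $\eps/\kappa$. In particular $\lambda_n\le C\beta_0$, and for $r\le s$,
\begin{equation}\label{eq:reg}
(s/r)^{1/2}\le\rho_s/\rho_r\le(s/r)^{0.51},\qquad (r/s)^{0.01}\le\lambda_s/\lambda_r\le(s/r)^{0.01}.
\end{equation}
\item We write $\hat q(k)=\sum_xq(x)e^{ik\cdot x}$, and $\|k\|$ for the distance on the torus from $k$ to $\{0,(\pi,\dots,\pi)\}$.
\item We set $G_{n,v}(x)=2(d/2\pi nv)^{d/2}e^{-d|x|^2/2nv}$ if $x_1+\dots+x_d-n$ is even, and $G_{n,v}(x)=0$ otherwise.
\end{itemize}

\subsection{Walks with an arbitrary memory}
We will switch the interactions on one at a time. Index the steps of the walk by $\Z$. An \emph{interval} $J=[s,t]$, with integers $s<t$, consists of the steps $s+1,\dots,t$. Its length is $|J|=t-s$ and its displacement is $\Delta_J=\omega(t)-\omega(s)$. Two intervals \emph{overlap} if they share a step, and $J$ \emph{covers} the time $a$ if $s<a<t$. For a union $A$ of intervals, $E^A$ averages over the steps of $A$ with all other steps frozen.

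Let $C_0$ be a constant depending only on $d$, to be chosen in Section~\ref{sec:B}. Put
\begin{equation}
V_J=\beta|J|^{-\alpha}\ind{\Delta_J=0},\qquad z_J=2C_0\beta|J|^{-\alpha}\rho_{|J|}^{-d}=2C_0\lambda_{|J|}|J|^{-2}.
\end{equation}
For a set $T$ of intervals, $V(T)$ and $z(T)$ denote the corresponding sums.

\begin{dfn}
A \emph{memory} is a finite set $S$ of intervals that is closed under taking subintervals. Its \emph{range} is the length of its longest member. We set
\begin{equation}
W_S=e^{z(S)-V(S)},\qquad Z_S=EW_S,\qquad \EE_S[F]=E[FW_S]/Z_S .
\end{equation}
An interval $J$ is \emph{full} in $S$ if all its proper subintervals belong to $S$. It is \emph{admissible} if it is full and $J\notin S$. It is \emph{exposed} if it is full and every member of $S$ that overlaps it is shorter than $J$.
\end{dfn}

The numbers $z_J$ do not affect $\EE_S$. They will make $Z_S$ increasing in $S$. If $S'=S\setminus T$ is a memory, then
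\begin{equation}\label{eq:drop}
W_S\le e^{z(T)}W_{S'},\qquad |W_S-W_{S'}|\le e^{z(T)}\big(z(T)+V(T)\big)W_{S'} .
\end{equation}
We call $e^{z(T)}$ the \emph{cost} of deleting $T$. To \emph{expose} a full interval $J$ is to delete all members that overlap $J$ and are at least as long as $J$. The result is again a memory.

If $B$ is admissible and has length $b$, then $S\cup\{B\}$ is a memory. Writing $\mathbf 1_B=\ind{\Delta_B=0}$ and $u_b=1-\exp(-\beta b^{-\alpha})$, we have
\begin{equation}\label{eq:add}
\EE_{S\cup\{B\}}F-\EE_SF=-\frac{u_b\Cov_S(F,\mathbf 1_B)}{1-u_b\EE_S\mathbf 1_B}.
\end{equation}

\begin{dfn}
An \emph{$(S,A)$-majorant} is a convex combination $\Psi$ of functions $E^AW_{S'}$, where the $S'\subset S$ are memories and every member of $S\setminus S'$ overlaps $A$. We write $F\preceq a$ on $(S,A)$ if, for some $(S,A)$-majorant $\Psi$, the inequality $|E^A[FW_S]|\le a\Psi$ holds for all values of the steps outside $A$.
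\end{dfn}

Such bounds can be added. They remain valid if $A$ is enlarged, and if $F$ is multiplied by a function of the steps outside $A$ of modulus at most $1$. If $S_1\subset S$ and all members of $S\setminus S_1$ overlap $A$, then an $(S_1,A)$-majorant is an $(S,A)$-majorant. Finally, deleting members that overlap $A$ does not destroy fullness or exposedness of an interval that does not overlap $A$. We use these facts without comment.

\subsection{Outline of the proof}
Cutting an $n$-step walk into two independent halves changes its partition function by a positive power of $n$ when $\eps>0$. For this reason the usual diagrammatic bounds, which cut at every vertex, are of no use here. We never cut the walk completely. Instead we control conditional laws of displacements, relative to majorants.

Call $q:\Z^d\to[0,\infty)$ \emph{regular at scale $\rho$} if
\begin{equation}
\max_xq(x)\le C_0\rho^{-d},\qquad \sum_xq(x)e^{|x|/\rho}\le C_0,\qquad |\hat q(k)|\le\tfrac34\ \text{ for }\|k\|\ge C_0/\rho .
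\end{equation}
We prove the following two statements by induction on $m$.
\begin{itemize}
\item[$(\HA_m)$] $|Y_m-y_m|\le y_m/2$.
\item[$(\HB_m)$] For every memory $S$ and every exposed interval $I$ of length $m$, there is an $(S,I)$-majorant $\Psi$ such that $x\mapsto E^I[\ind{\Delta_I=x}W_S]/\Psi$ is regular at scale $\rho_m$, for all values of the steps outside $I$.
\end{itemize}
The induction rests on three propositions.

\begin{prp}\label{prp:B}
If $(\HA_r)$ and $(\HB_r)$ hold for all $r<m$, then $(\HB_m)$ holds.
\end{prp}

\begin{prp}\label{prp:llt}
Assume $(\HA_r)$ for $r<m$ and $(\HB_r)$ for $r\le m$. Let $S$ have range at most $m$, let $B$ be admissible with $b=|B|\le m$, and let $F$ be a function of the steps outside $B$ with $|F|\le1$. Then, as $\theta_b\to0$, we have $R_b\asymp\rho_b$ and, uniformly in $x$,
\begin{equation}\label{eq:llt}
\EE_S\big[F\,\big(\ind{\Delta_B=x}-G_{b,v_b}(x)\big)\big]=o(\rho_b^{-d}).
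\end{equation}
Moreover, for fixed $\delta>0$, we have $v_b/v_m\to1$ as $\theta_m\to0$, uniformly for $\delta m\le b\le m$.
\end{prp}

\begin{prp}\label{prp:flow}
Assume $(\HA_r)$ for $r<m$ and $(\HB_r)$ for $r\le m$, and let $a=\lfloor m/2\rfloor$. As $\theta_m\to0$,
\begin{equation}
R_m^2-R_a^2-R_{m-a}^2=\frac{2\kappa}d\,\beta m^{1+\eps}v_m^{1-d/2}\,\big(\log2+o(1)\big).
\end{equation}
\end{prp}

\begin{proof}[Proof of Theorem~\ref{thm:main}, except for the scaling limit]
Assume $(\HA_r)$ and $(\HB_r)$ for $r<m$. Proposition~\ref{prp:B} gives $(\HB_m)$. Let $\bar v=(av_a+(m-a)v_{m-a})/m$. By Proposition~\ref{prp:llt}, $\bar v/v_m\to1$ as $\theta_m\to0$. Proposition~\ref{prp:flow} therefore gives, for both $j=a$ and $j=m-a$,
\[
Y_m-\bar v^{d/2}=\kappa\beta m^\eps\big(\log2+o(1)\big)=(y_m-y_j)\big(1+o(1)\big).
\]
The number $\bar v^{d/2}$ lies between $Y_a$ and $Y_{m-a}$. Hence, for small $\theta_m$,
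\begin{equation}\label{eq:rec}
|Y_m-y_m|\le\max_{j\in\{a,m-a\}}\big\{|Y_j-y_j|+\eta(\theta_m)(y_m-y_j)\big\},
\end{equation}
where $\eta$ is a non-decreasing function with $\eta(0+)=0$.

Choose $m_1$ large and $\beta_0$ small so that $\eta(\theta_m)\le1/2$ for $m\ge m_1$. Reduce $\beta_0$ so that $(\HA_m)$ holds for $m<m_1$, which is possible because $Y_m=y_m=1$ at $\beta=0$. Then \eqref{eq:rec} gives $(\HA_m)$ for $m\ge m_1$, and the induction is complete. Since $R_n/\rho_n=(Y_n/y_n)^{1/d}$, the two-sided bound follows.

Now let $\theta'>\lim_n\theta_n=\eps(1+1/\kappa)$. Iterating \eqref{eq:rec} gives $|Y_n-y_n|\le\eta(\theta')y_n+O(1)$ as $n\to\infty$. Since $y_n\to\infty$, we obtain
\begin{equation}\label{eq:Y}
Y_n=y_n[1+\cR(n)].
\end{equation}
This proves (a) and the first assertion of (b).
\end{proof}

Several ingredients have well-known ancestors. Renormalisation by grouping steps along the chain is due to de Gennes \cite{dg79}. Lemma~\ref{lmm:mono} follows the inductive proof of the Lov\'asz local lemma, as discussed in \cite{ss05}. Lemma~\ref{lmm:lace} combines the greedy construction of laces by Brydges and Spencer \cite{bs85} with the method of duplicated variables, used for example in \cite{l74}.

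\subsection{Organization of the paper}
Section~\ref{sec:cons} collects consequences of $(\HB_r)$, and Section~\ref{sec:lace} contains the expansion for two copies. Propositions~\ref{prp:B} and~\ref{prp:llt} are proved in Section~\ref{sec:llt}, and Proposition~\ref{prp:flow} in Section~\ref{sec:flow}. Section~\ref{sec:end} gives the scaling limit and Theorem~\ref{thm:gap}. Section~\ref{sec:notes} describes what remains open.

\section{Consequences of the induction hypothesis}\label{sec:cons}
We begin with the cost of deleting interactions.

\begin{lmm}\label{lmm:cost}
\begin{itemize}
\item[(i)] If no member of $S$ contains $I$, then the set $T$ of members of length at least $\ell$ that overlap $I$ satisfies $z(T)\le C\lambda_\ell|I|/\ell$. In particular, exposing an admissible interval costs at most $2$.
\item[(ii)] If $J$ and all members that overlap it have length at most $m$, then exposing $J$ costs at most $2(m/|J|)^{0.01}$.
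\end{itemize}
\end{lmm}
\begin{proof}
In (i), each member of $T$ has an endpoint in the interior of $I$. So there are at most $2|I|$ of each length, and $\sum_{r\ge\ell}\lambda_rr^{-2}\le C\lambda_\ell/\ell$ by \eqref{eq:reg}. In (ii), at most $2r$ intervals of length $r\ge|J|$ overlap $J$. So the deleted set has $z\le C\beta_0(1+\log(m/|J|))$.
\end{proof}

In the rest of this section we assume $(\HB_r)$ for $r\le m$.

\begin{lmm}\label{lmm:mono}
If $S'\subset S$ are memories of range at most $m$, then $Z_{S'}\le Z_S$.
\end{lmm}
\begin{proof}
We use induction on the number of members of $S$. Let $J$ be a longest member of $S\setminus S'$. Then $S_1=S\setminus\{J\}$ is a memory that contains $S'$, and $J$ is admissible in $S_1$. Expose $J$ and apply $(\HB_{|J|})$. By the induction hypothesis, the resulting majorant has expectation at most $Z_{S_1}$. Thus $\EE_{S_1}\mathbf 1_J\le2C_0\rho_{|J|}^{-d}$, that is, $\EE_{S_1}V_J\le z_J$. By Jensen's inequality,
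\[
Z_S\ge Z_{S_1}\exp(z_J-\EE_{S_1}V_J)\ge Z_{S_1}\ge Z_{S'}.\qedhere
\]
\end{proof}

Let $S$ have range at most $m$. By Lemma~\ref{lmm:mono}, $F\preceq a$ implies $|\EE_SF|\le a$. In particular, for $B$ admissible and $J$ full, both of length at most $m$,
\begin{gather}
\max_x\PP_S(\Delta_B=x)\le2C_0\rho_{|B|}^{-d},\qquad \EE_Se^{|\Delta_B|/\rho_{|B|}}\le2C_0,\label{eq:adm}\\
\EE_S|\Delta_J|^4\le C\rho_{|J|}^4(m/|J|)^{0.01}\le C\rho_m^4(|J|/m)^{1.9}.\label{eq:mom}
\end{gather}
Also, if $S'=S\setminus T$ is a memory, the first bound in \eqref{eq:drop} gives
\begin{equation}\label{eq:tv}
E|W_S-W_{S'}|\le2(e^{z(T)}-1)Z_S .
\end{equation}

The next lemma puts no restriction on the range of $S$.

\begin{lmm}\label{lmm:prod}
Let $J_1,\dots,J_N$ be non-overlapping exposed intervals of length at most $m$, with union $A$.
\begin{itemize}
\item[(i)] Let $e_i\supset J_i$ be intervals such that $e_i$ does not overlap $J_j$ for $j>i$. Then, on $(S,A)$,
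\[
\prod_i\ind{\Delta_{e_i}=x_i}\preceq\prod_iC_0\rho_{|J_i|}^{-d}.
\]
\item[(ii)] Suppose that no member of $S$ overlaps two of the $J_i$. Then there are an $(S,A)$-majorant $\Psi$ and functions $q_i$, regular at scale $\rho_{|J_i|}$ and depending on the steps outside $A$, such that
\[
E^A\Big[\prod_i\ind{\Delta_{J_i}=x_i}\,W_S\Big]=\Psi\prod_iq_i(x_i).
\]
\end{itemize}
\end{lmm}
\begin{proof}
(i) Only the last indicator depends on the steps of $J_N$, and it fixes $\Delta_{J_N}$ in terms of the other steps. Apply $(\HB_{|J_N|})$. In each memory of the resulting majorant, $J_1,\dots,J_{N-1}$ are still exposed, so we may iterate.

(ii) Write $W_S=W^{(0)}\prod_iW^{(i)}$, where $W^{(i)}$ collects the members that overlap $J_i$. The majorant for $J_i$ has the form $\Psi_iW^{(0)}\prod_{j\ne i}W^{(j)}$, where $\Psi_i$ does not depend on the steps in $A$. Take $q_i(x)=E^{J_i}[\ind{\Delta_{J_i}=x}W^{(i)}]/\Psi_i$ and $\Psi=W^{(0)}\prod_i\Psi_i$. This is a majorant because an intersection of memories is a memory.
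\end{proof}

An \emph{$(M,\ell)$-tiling} of an interval is a partition into $M\ge3$ consecutive blocks, of which the first $M-1$ have length $\ell$ and the last has length in $[\ell,2\ell)$. If all the blocks are exposed, then no member contains a block. Hence Lemma~\ref{lmm:prod}(ii) applies to the odd-numbered blocks, and also to the even-numbered ones.

\section{The lace expansion for two copies}\label{sec:lace}
The following lemma says that two walks can exchange their middle parts, unless a chain of loops crosses one of the two margins.

\begin{lmm}\label{lmm:lace}
Let $B$ be an interval of length $b$. Let $A^-$ and $A^+$ be the intervals of length $2g$ adjacent to $B$ on the left and right, and let $A=A^-\cup A^+$. Let $b,g\le m$, and assume $(\HB_r)$ for $r\le g$. Let $S$ and $S'$ be memories such that:
\begin{itemize}
\item they have the same members inside $A\cup B$, including all subintervals of $A^-$ and of $A^+$;
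\item none of their members contains $B$;
\item their members that overlap $A\cup B$ have length at most $m$.
\end{itemize}
Then, for two walks $\omega$ and $\omega'$,
\[
(E^AW_S)(\omega)\,(E^AW_{S'})(\omega')=\Sigma+\Theta .
\]
Here $\Sigma$ is invariant under exchanging the steps of $\omega$ and $\omega'$ in $B$, and
\begin{equation}\label{eq:Theta}
|\Theta|\le C\lambda_b\,(b/m)^{3/4}(m/g)^3\,\Psi ,
\end{equation}
where $\Psi$ is a convex combination of products of an $(S,A)$-majorant in $\omega$ and an $(S',A)$-majorant in $\omega'$.
\end{lmm}
\begin{proof}
\emph{Step 1: the expansion.} For $J\in S\cup S'$, let
\[
U_J=1-\exp\big(-V_J(\omega)\ind{J\in S}-V_J(\omega')\ind{J\in S'}\big).
\]
Then
\[
W_S(\omega)W_{S'}(\omega')=e^{z(S)+z(S')}\sum_{\Gamma\subset S\cup S'}\prod_{J\in\Gamma}(-U_J).
\]
Let $a_0$ be the right endpoint of $B$. Say that $\Gamma$ \emph{crosses on the right} if each of the times $a_0,\dots,a_0+g-1$ is covered by a member of $\Gamma$. Define crossing on the left symmetrically.

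If $\Gamma$ crosses on neither side, it has uncovered times $a^-$ and $a^+$ in the two margins. Each member of $\Gamma$ then either lies in $[a^-,a^+]$ or does not overlap it. So the term of $\Gamma$ is invariant under exchanging the steps of the two walks in $[a^-,a^+]$. After integration over $A$, it is invariant under the exchange in $B$. These terms form $\Sigma$. The remainder $\Theta$ is the sum over right crossings, plus the sum over left crossings, minus the sum over double crossings.

\emph{Step 2: laces.} Suppose that $\Gamma$ crosses on the right. Order intervals by decreasing right endpoint, and then by increasing left endpoint. Given $a_{i-1}$, let $e_i=[s_i,a_i]$ be the first member of $\Gamma$ that covers $a_{i-1}$. Stop at the first $N$ with $a_N\ge a_0+g$. Put
\[
r_i=a_i-a_{i-1},\qquad \ell_i=r_i\wedge g,\qquad J_i=[a_{i-1},a_{i-1}+\ell_i]\subset A^+,
\]
and $J_0=B$, $\ell_0=b$. Note that $\ell_i=r_i$ for $1\le i<N$. By the choice of $e_{i-1}$, or by hypothesis if $i=1$,
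\begin{equation}\label{eq:s}
1\le a_{i-1}-s_i\le\ell_{i-1}.
\end{equation}

A set $\Gamma$ produces a given sequence $(e_i)$ exactly when it contains every $e_i$ and, for each $i$, contains no interval that covers $a_{i-1}$ and precedes $e_i$. Each of these prescribed or forbidden intervals contains some $J_i$. Summing over $\Gamma$ gives a factor $1-U_J\in[0,1]$ for every other $J$. Let $S_*$ and $S'_*$ be obtained by exposing $J_1,\dots,J_N$. The contribution of $(e_i)$ is then bounded in modulus by
\begin{equation}\label{eq:onelace}
e^{z(S\setminus S_*)+z(S'\setminus S'_*)}\,W_{S_*}(\omega)W_{S'_*}(\omega')\prod_{i=1}^N\big(V_{e_i}(\omega)+V_{e_i}(\omega')\big).
\end{equation}

To bound the cost, assign each deleted interval to the smallest $i$ for which it overlaps $J_i$ and has length $r\ge\ell_i$. Such an interval does not contain $J_{i-1}$. So, for given $i$ and $r$, there are at most $\ell_i+(r\wedge\ell_{i-1})$ of them. Consequently
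\[
z(S\setminus S_*)+z(S'\setminus S'_*)\le C\beta_0\sum_{i=1}^N\big(1+\log_+(\ell_{i-1}/\ell_i)\big).
\]
Expand the product in \eqref{eq:onelace} and apply Lemma~\ref{lmm:prod}(i) to each walk. After summing over the $s_i$ by means of \eqref{eq:s}, the coefficient of the majorant is at most
\begin{equation}\label{eq:coef}
\prod_{i=1}^NC\beta\rho_{\ell_i}^{-d}\,(1\vee\ell_{i-1}/\ell_i)^{0.05}\sum_{j=1}^{\ell_{i-1}}(r_i+j)^{-\alpha}.
\end{equation}

\emph{Step 3: the sum over laces.} Since $\alpha\ge0.45$,
\[
\sum_{j\le\ell}(r+j)^{-\alpha}\le Cr^{1-\alpha}\min\{\ell/r,(\ell/r)^{0.55}\}.
\]
By \eqref{eq:reg}, replacing $\ell_N$ with $r_N\le m$ in the last factor of \eqref{eq:coef} loses at most $(m/g)^2$. So \eqref{eq:coef} is at most $(m/g)^2\prod_iw(\ell_{i-1},r_i)$, where
\[
w(\ell,r)=C\frac{\lambda_\ell}r\min\{(\ell/r)^{0.9},(\ell/r)^{0.7}\}.
\]
For all $\ell,D\ge1$ we claim that
\begin{equation}\label{eq:super}
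\sum_{r\ge D}w(\ell,r)+\sum_{r<D}w(\ell,r)\Big(\frac r{D-r}\Big)^{3/4}\le C'\lambda_\ell\Big(\frac\ell D\Big)^{3/4}.
\end{equation}
The terms with $r\le D/2$ are controlled by $\sum_rw(\ell,r)r^{3/4}\le C\lambda_\ell\ell^{3/4}$. The others are controlled by $w(\ell,r)\le C\lambda_\ell r^{-1}(\ell/r)^{3/4}$. This proves the claim.

Let $Q(\ell,D)$ be the sum of $w(\ell,r_1)w(r_1,r_2)\cdots w(r_{N-1},r_N)$ over all sequences whose partial sums first reach $D$ at the last term. Then
\[
Q(\ell,D)=\sum_{r\ge D}w(\ell,r)+\sum_{r<D}w(\ell,r)Q(r,D-r).
\]
We may assume $C'\lambda_r\le1$ for all $r$. Induction on $D$ and \eqref{eq:super} then give $Q(\ell,D)\le C'\lambda_\ell(\ell/D)^{3/4}$. Thus the right crossings obey \eqref{eq:Theta} with the coefficient
\[
\varepsilon=C'\lambda_b(b/g)^{3/4}(m/g)^2 .
\]
The same holds for the left crossings.

For double crossings, construct both laces. No member contains $B$, so the two constructions examine disjoint families of intervals, and the intervals of each lace do not overlap the opposite margin. The preceding bounds therefore multiply and give $\varepsilon^2$. This proves the lemma if $\varepsilon\le1$. If $\varepsilon>1$, take $\Sigma=0$.
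\end{proof}

Let $f_\ell(k)=\EE_\ell e^{ik\cdot\omega(\ell)}$. We deduce that an exposed piece of the walk can be replaced by an independent copy of the $\ell$-step model.

\begin{lmm}\label{lmm:replace}
Assume $(\HB_r)$ for $r\le\ell$, and let $J$ be an exposed interval of length $\ell$. Then, on $(S,J)$ and with a majorant that does not depend on $k$,
\[
e^{ik\cdot\Delta_J}-f_\ell(k)\preceq C(1+|k|\rho_\ell)\,\theta_\ell^{1/10}.
\]
\end{lmm}
\begin{proof}
We may assume that $\theta_\ell$ is small. Let $g=\lceil\theta_\ell^{1/4}\ell\rceil$, and write $J=A^-\cup B\cup A^+$ as in Lemma~\ref{lmm:lace}, so that $b\ge\ell/2$. Let $S'$ consist of the subintervals of $J$ that do not contain $B$, and let $\psi=\EE_{S'}e^{ik\cdot\Delta_B}$.

We prove the bound with $\psi$ in place of $f_\ell(k)$, for every $S$ in which $J$ is full and all members overlapping $J$ have length at most $\ell$. This suffices: taking $S$ to be the set of all subintervals of $J$ then bounds $|f_\ell(k)-\psi|$, by Lemma~\ref{lmm:mono}.

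First, exposing $A^\pm$ and applying $(\HB_{2g})$ gives
\[
|e^{ik\cdot\Delta_J}-e^{ik\cdot\Delta_B}|\le|k|\big(|\Delta_{A^-}|+|\Delta_{A^+}|\big)\preceq C|k|\rho_\ell(g/\ell)^{0.49}.
\]
Next, let $T$ be the set of members that contain $B$, and let $S_1=S\setminus T$. There are at most $\ell^2$ such members, so $z(T)\le C\lambda_\ell$. Exposing $B$ and applying $(\HB_b)$ shows that $V(T)\preceq C\lambda_\ell$ on $(S_1,J)$. By \eqref{eq:drop}, we may replace $W_S$ by $W_{S_1}$ with an error that is at most $C\lambda_\ell$ times a majorant.

Finally, apply Lemma~\ref{lmm:lace} to $S_1$ and $S'$ with $m=\ell$. Multiply the identity by $e^{ik\cdot\Delta_B(\omega)}-e^{ik\cdot\Delta_B(\omega')}$, and integrate over the steps of $B$ in both walks. The term $\Sigma$ vanishes by symmetry. The left-hand side becomes
\[
Z_{S'}\,E^J\big[(e^{ik\cdot\Delta_B}-\psi)W_{S_1}\big].
\]
By Lemma~\ref{lmm:mono}, each majorant for the second walk integrates to at most $Z_{S'}$. Hence $e^{ik\cdot\Delta_B}-\psi\preceq C\lambda_\ell\theta_\ell^{-3/4}\le C\theta_\ell^{1/4}$ on $(S_1,J)$.

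None of the majorants used depends on $k$, and we take their average.
\end{proof}

\section{Local limit estimates}\label{sec:llt}
\begin{lmm}\label{lmm:blocks}
Assume $(\HA_r)$ and $(\HB_r)$ for $r<2\ell$, and let $\theta_\ell$ be small enough. Suppose that $I$ has an $(M,\ell)$-tiling whose blocks are all exposed in $S$. Then there is an $(S,I)$-majorant $\Psi$ such that, for all $x$,
\[
\big|E^I\big[\big(\ind{\Delta_I=x}-G_{|I|,v_\ell}(x)\big)W_S\big]\big|\le C\big(M^{-1/2}+M^3\theta_\ell^{1/10}\big)(M\rho_\ell^2)^{-d/2}\,\Psi .
\]
\end{lmm}
\begin{proof}
Write $\rho=\rho_\ell$, and let $J_1,\dots,J_M$ be the blocks. We may assume that $x$ has the parity of $|I|$. We apply Fourier inversion to $k\mapsto E^I[e^{ik\cdot\Delta_I}W_S]$.

For $\|k\|\ge C_0/\rho$, apply Lemma~\ref{lmm:prod}(ii) to the odd blocks. Bound two of the factors $\hat q_i$ in $L^2$, using $\sum_xq_i(x)^2\le C_0^2\rho^{-d}$, and bound the others by $3/4$. This region contributes at most $C(3/4)^{M/2}\rho^{-d}$ times a majorant, which is sufficient.

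The remaining region consists of two balls, which contribute equally by parity. For $|k|<C_0/\rho$, replace the factors $e^{ik\cdot\Delta_{J_i}}$ by $f_{|J_i|}(k)$ one after another. Lemma~\ref{lmm:replace} gives
\[
e^{ik\cdot\Delta_I}-\prod_if_{|J_i|}(k)\preceq CM\theta_\ell^{1/10}.
\]
After integration over the ball, this error is at most $CM\theta_\ell^{1/10}\rho^{-d}$ times a majorant.

It remains to compare the product with a Gaussian. By $(\HB_\ell)$, the law of $\omega(\ell)$ for the memory of all proper subintervals of $[0,\ell]$ is regular at scale $\rho$. Adding the interval $[0,\ell]$ multiplies this law by at most $\exp z_{[0,\ell]}\le1.01$. Hence
\[
f_\ell(k)=1-\frac{R_\ell^2|k|^2}{2d}+O(\rho^3|k|^3),\qquad |f_\ell(k)|\le\tfrac45\ \text{ for }\|k\|\ge C_0/\rho .
\]
Iterating the inequality $1-|f_\ell(2k)|^2\le4(1-|f_\ell(k)|^2)$ now gives $|f_\ell(k)|\le e^{-c\rho^2|k|^2}$ on the ball. The last block contributes a factor $1+O(\rho^2|k|^2)$ of modulus at most $1$. So, with $t=\sqrt M\rho|k|$,
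\[
\Big|\prod_if_{|J_i|}(k)-e^{-|I|v_\ell|k|^2/2d}\Big|\le CM^{-1/2}(1+t^3)e^{-ct^2}.
\]
Integrating this bound, and adding the Gaussian tail outside the ball, completes the proof.
\end{proof}

\subsection{Proof of Proposition~\ref{prp:B}}\label{sec:B}
We choose $C_0$ so large that the following two statements hold.
\begin{itemize}
\item For every $m$, any function within a factor $1\pm0.01$ of the $m$-step law of simple random walk is regular at every scale in $[\sqrt m,2\sqrt m]$.
\item For all large $\rho$ and $nv\in[\rho^2/5,3\rho^2]$, the function $G=G_{n,v}$ satisfies
\begin{gather*}
2\rho^d\max G+1\le C_0,\qquad 2\sum_xG(x)e^{|x|/\rho}+1\le C_0,\\
\hat G(0)\le1.1,\qquad |\hat G(k)|\le0.1\ \text{ for }\|k\|\ge C_0/\rho .
\end{gather*}
\end{itemize}
Both follow from standard Gaussian estimates, with Poisson summation for $\hat G$.

Let $I$ be exposed with $|I|=m$, and set $q(x)=E^I[\ind{\Delta_I=x}W_S]$. We will choose $\zeta$, $M$, $m_0$ and $\beta_0$ in this order.

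If $m<m_0$, then at most $2m_0^2$ members overlap $I$. For small $\beta_0$, the function $q/E^IW_S$ is therefore within a factor $1\pm0.01$ of the law of simple random walk, and it is regular at scale $\rho_m$.

Let $m\ge m_0$ and $\rho=\rho_m$. First take a $(32,\lfloor m/32\rfloor)$-tiling of $I$ and expose its blocks. By Lemma~\ref{lmm:cost}(i) this costs at most $2$. Each block $J_i$ has $\rho_{|J_i|}\le\rho/4$, so
\[
e^{2|\Delta_I|/\rho}\le\frac12\prod_{i\text{ odd}}e^{|\Delta_{J_i}|/\rho_{|J_i|}}+\frac12\prod_{i\text{ even}}e^{|\Delta_{J_i}|/\rho_{|J_i|}} .
\]
Lemma~\ref{lmm:prod}(ii) yields a majorant $\Psi_2$ with
\begin{equation}\label{eq:tail}
\sum_xq(x)e^{2|x|/\rho}\le C_1\Psi_2,\qquad C_1=2C_0^{16}.
\end{equation}

Next, starting again from $S$, take an $(M,\ell)$-tiling with $\ell=\lfloor m/M\rfloor$ and expose its blocks. Given $\zeta>0$, take $M$ large, then $m_0$ large, then $\beta_0$ small. The cost of exposure is then at most $1.01$, and Lemma~\ref{lmm:blocks} gives majorants $\Psi_0,\Psi_1$ with
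\begin{equation}\label{eq:env}
q(x)\le1.01\big(G(x)\Psi_0+\zeta\rho^{-d}\Psi_1\big),\qquad G=G_{m,v_\ell}.
\end{equation}
Also $mv_\ell\in[\rho^2/5,3\rho^2]$, by $(\HA_\ell)$ and \eqref{eq:reg}.

Let $\Psi=0.9\Psi_0+0.05\Psi_1+0.05\Psi_2$. Write $q/\Psi=q_1+q_2$ with $q_1=\min\{q/\Psi,1.2G\}$. By \eqref{eq:tail} and \eqref{eq:env},
\[
0\le q_2\le21\zeta\rho^{-d},\qquad \sum_xq_2(x)e^{2|x|/\rho}\le20C_1 .
\]
Splitting the sum at $|x|=L\rho$, with $L\ge1$, gives
\[
\sum_xq_2(x)e^{|x|/\rho}\le C\zeta L^de^L+20C_1e^{-L}.
\]
We fix $L$ and then $\zeta\le1/21$ so that this is at most $0.01$. The first two conditions of regularity now follow from the choice of $C_0$.

For the third, note that $|q_1-0.6G|\le0.6G$. Hence, for $\|k\|\ge C_0/\rho$,
\[
|\hat q(k)|/\Psi\le0.6\big(\hat G(0)+|\hat G(k)|\big)+0.01\le0.73 .
\]
This proves $(\HB_m)$.\qed

\subsection{Proof of Proposition~\ref{prp:llt}}
Fix a large $M$, and take any $(M,\ell)$-tiling of $B$. Let $S_1=S\setminus T$ be obtained by exposing its blocks. No member of $S$ contains $B$, so $z(T)\le C_M\lambda_b$ by Lemma~\ref{lmm:cost}(i). Lemmas~\ref{lmm:blocks} and~\ref{lmm:mono} give, for small $\theta_b$,
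\begin{equation}\label{eq:S1}
\big|E\big[F\big(\ind{\Delta_B=x}-G_{b,v_\ell}(x)\big)W_{S_1}\big]\big|\le\big(CM^{-1/2}+C_M\theta_b^{1/10}\big)\rho_b^{-d}Z_S .
\end{equation}
We must replace $W_{S_1}$ by $W_S$. For the term containing $G$ we use \eqref{eq:tv}. For the other term, \eqref{eq:drop} and \eqref{eq:S1} with $F=1$ reduce the problem to showing that
\begin{equation}\label{eq:two}
\sum_{J\in T}E\big[V_J\ind{\Delta_B=x}W_{S_1}\big]\le C_M\lambda_b\rho_b^{-d}Z_S .
\end{equation}

Suppose that an interval $J'$ shares at least one time with $B$. A member of $S_1$ of length at least $2\ell$ does not overlap $B$. If such a member overlaps $J'$, it must therefore have an endpoint in $J'$. Counting as in Lemma~\ref{lmm:cost}, we see that exposing $J'$ in $S_1$ costs at most $C(1+\ell/|J'|)^{0.01}$.

For each $J\in T$ we choose two full intervals that share a time with $B$. The first, $J'$, lies in one of $J$ and $B$ and does not overlap the other. The second, $J''$, has length $\ell$ and lies in the other. We expose both and apply Lemma~\ref{lmm:prod}(i), integrating over $J'$ first. Recall that $|J|\ge\ell$.

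\emph{Case $|J|\le3b$.} Let $r\in[1,4b]$ be the number of steps in the symmetric difference of $J$ and $B$. There are at most $4r$ intervals $J$ with a given $r$. Take $J'$ of length $\ell\wedge\lceil r/2\rceil$ in the longer component of the symmetric difference. Both $J'$ and $J''$ are full in $S_1$, because no interval shorter than $\ell$ was deleted. By \eqref{eq:reg}, the term of $J$ in \eqref{eq:two} is at most
\[
C_M\beta b^{-\alpha}\rho_b^{-2d}(b/r)^{1.6}Z_S .
\]
Since $\sum_{r\le4b}r(b/r)^{1.6}\le Cb^2$, the sum of these terms obeys the required bound.

\emph{Case $|J|>3b$.} Since $J$ does not contain $B$, the part $J'$ of $J$ outside $B$ is a single interval, of length at least $2|J|/3$. It is full in $S_1$, since its subintervals do not overlap $B$. The term of $J$ is at most $C_M\lambda_{|J|}|J|^{-2}\rho_b^{-d}Z_S$. There are at most $2b$ such $J$ of each length, so these terms also obey the bound. This proves \eqref{eq:two}.

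Thus \eqref{eq:S1} holds with $W_S$ in place of $W_{S_1}$. Apply it with $F=1$, $B=[0,b]$ and $S$ the set of proper subintervals of $B$. The exponential moment in \eqref{eq:adm} lets us pass from probabilities to second moments. Adding $B$ to $S$ changes the second moment by a factor $1+O(z_B)$. Hence $v_b/v_\ell\to1$, if we let first $\theta_b\to0$ and then $M\to\infty$.

It follows that $R_b\asymp\rho_b$, and that $v_\ell$ may be replaced by $v_b$ in \eqref{eq:S1}. This proves \eqref{eq:llt}. For the last assertion, use the same $\ell=\lfloor m/M'\rfloor$ for all $b\in[\delta m,m]$, and let first $\theta_m\to0$ and then $M'\to\infty$.\qed

\section{Growth of the mean-square displacement}\label{sec:flow}
In this section we prove Proposition~\ref{prp:flow}. Write $\Delta=\Delta_{[0,m]}$. Start with the memory consisting of the subintervals of $[0,a]$ and of $[a,m]$. For this memory the two halves are independent and centred, so the mean of $|\Delta|^2$ is $R_a^2+R_{m-a}^2$.

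Now add the subintervals $B$ of $[0,m]$ that cover $a$, in order of increasing length. Let $S$ denote the memory just before $B$ is added, and let $b=|B|$. Then $B$ is admissible, and \eqref{eq:add} gives
\begin{equation}\label{eq:sum}
R_m^2-R_a^2-R_{m-a}^2=-\sum_B\frac{u_b\Cov_S(|\Delta|^2,\mathbf 1_B)}{1-u_b\EE_S\mathbf 1_B}.
\end{equation}
By \eqref{eq:adm}, each denominator lies in $[1-z_B,1]$.

Let $J$ be a subinterval of $[0,a]$ or $[a,m]$ that does not overlap $B$. Expose $B$ and apply $(\HB_b)$. Then apply \eqref{eq:mom} to each memory of the majorant, and use Lemma~\ref{lmm:mono}. This gives
\begin{equation}\label{eq:mom2}
\EE_S\big[(1+\rho_b^d\mathbf 1_B)|\Delta_J|^4\big]\le C\rho_m^4(|J|/m)^{1.9}.
\end{equation}
The same bound holds for $J=B$, by \eqref{eq:mom}. We now fix a small $\delta>0$ and treat short and long loops separately.

\paragraph{Short loops.} We claim that, for $b<\delta m$,
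\begin{equation}\label{eq:short}
|\Cov_S(|\Delta|^2,\mathbf 1_B)|\le C\rho_b^{-d}\rho_m^2(b/m)^{1/20}.
\end{equation}
Let $g=\lceil m(b/m)^{1/8}\rceil$, and let $A$ be the union of the two margins of $B$ of length $2g$. For small $\delta$ they lie in $[0,a]$ and $[a,m]$. Set
\[
X=\Delta-\Delta_{A^-}-\Delta_B-\Delta_{A^+},\qquad L=(m/b)^{1/8},\qquad F=|X|^2\wedge L\rho_m^2 .
\]
By \eqref{eq:mom2} and the Cauchy--Schwarz inequality, replacing $|\Delta|^2$ by $|X|^2$ changes the covariance by at most $C\rho_b^{-d}\rho_m^2(g/m)^{0.4}$. Replacing $|X|^2$ by $F$ changes it by at most $C\rho_b^{-d}\rho_m^2/L$. Both errors are within \eqref{eq:short}.

The function $F$ does not depend on the steps in $A\cup B$, and
\[
Z_S^2\Cov_S(F,\mathbf 1_B)=(E\otimes E)\big[F(\omega)\big(\mathbf 1_B(\omega)-\mathbf 1_B(\omega')\big)W_S(\omega)W_S(\omega')\big].
\]
Apply Lemma~\ref{lmm:lace} with $S'=S$. The term $\Sigma$ vanishes by symmetry. In each memory $S_1$ that occurs in the bound on $\Theta$, the interval $B$ is still admissible. Hence $E[\mathbf 1_BW_{S_1}]\le2C_0\rho_b^{-d}Z_S$ and $Z_{S_1}\le Z_S$. Therefore
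\[
|\Cov_S(F,\mathbf 1_B)|\le CL\rho_m^2\rho_b^{-d}(b/m)^{3/4}(m/g)^3\le C\rho_m^2\rho_b^{-d}(b/m)^{1/4},
\]
which proves \eqref{eq:short}.

At most $b$ intervals of length $b$ cover $a$. So the short loops contribute to \eqref{eq:sum} at most
\begin{equation}\label{eq:shortsum}
C\rho_m^2\sum_{b<\delta m}\frac{\lambda_b}b\Big(\frac bm\Big)^{1/20}\le C\delta^{0.04}\lambda_m\rho_m^2 .
\end{equation}

\paragraph{Long loops.} Let $b\ge\delta m$ and $X=\Delta-\Delta_B$, which depends only on the steps outside $B$. By \eqref{eq:mom2}, we may truncate $X$ and $\Delta_B$ at a large multiple of $\rho_m$ and then apply \eqref{eq:llt}. As $\theta_m\to0$, this gives
\begin{align*}
\EE_S\mathbf 1_B&=G_{b,v_b}(0)+o(\rho_m^{-d}),\\
\EE_S[|X|^2\mathbf 1_B]&=G_{b,v_b}(0)\,\EE_S|X|^2+o(\rho_m^{2-d}),\\
\EE_S|\Delta|^2&=\EE_S|X|^2+bv_b+o(\rho_m^2).
\end{align*}
Since $\Delta=X$ when $\mathbf 1_B=1$, and since $v_b/v_m\to1$, we find for even $b$ that
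\[
-\Cov_S(|\Delta|^2,\mathbf 1_B)=\frac{4\kappa}d\,(bv_m)^{1-d/2}\,\big(1+o(1)\big).
\]
For odd $b$ the covariance is zero.

The number of intervals $B$ of length $b$ is $\min\{b,m-b\}+O(1)$. Also $u_b=\beta b^{-\alpha}(1+o(1))$ and $b^{-\alpha}b^{1-d/2}=b^{\eps-1}$. Recall that $\theta_m\to0$ forces $\eps\to0$. The long loops thus contribute
\[
\frac{2\kappa}d\,\beta m^{1+\eps}v_m^{1-d/2}\Big(\int_\delta^1\frac{\min\{t,1-t\}}t\,dt+o(1)\Big).
\]
The integral equals $\log2-\delta$, and $\beta m^{1+\eps}v_m^{1-d/2}\asymp\lambda_m\rho_m^2$. Combining this with \eqref{eq:shortsum}, and letting $\delta\to0$ last, proves Proposition~\ref{prp:flow}.\qed

\section{The critical point and the scaling limit}\label{sec:end}
The induction is now complete, so Section~\ref{sec:cons} and Proposition~\ref{prp:llt} apply to every memory.

\begin{proof}[Proof of Theorem~\ref{thm:gap}]
Adding an admissible interval $B$ of length $b$ to $S$ decreases $\log Ee^{-V(S)}$ by
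\[
h(S,B)=-\log\big(1-u_b\EE_S\mathbf 1_B\big).
\]
This vanishes for odd $b$, and it is always at most $Cz_B$. For even $b$, \eqref{eq:llt} and \eqref{eq:Y} give
\begin{equation}\label{eq:h}
h(S,B)=\frac{4\kappa}d\,\frac{\lambda_b}{b^2}\,[1+\cR(b)],
\end{equation}
uniformly in $S$ and $B$.

To pass from $c_n^{b-1}$ to $c_n^b$, we add $n-b+1$ admissible intervals of length $b$. Dividing by $n$ and letting $n\to\infty$, we see that $\log(\mu_{b-1}/\mu_b)$ is zero for odd $b$, and is given by the right-hand side of \eqref{eq:h} for even $b$. The sequence $\lambda_b$ is slowly varying. Summing over $b>\tau$ therefore gives
\begin{equation}
\log\frac{p_c}{p_c^\tau}=\frac{2\kappa}d\,\frac{\lambda_\tau}\tau\,[1+\cR(\tau)].
\end{equation}
If $\eps>0$, then $\kappa\lambda_\tau\to\eps$ and $2\eps/d=2\nu-1$. If $\eps=0$, then $\kappa\lambda_\tau\sim1/\log\tau$. This proves both statements about the critical point.

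Next let $\Lambda_n=\log(c_n^2/c_{2n})$. It is the sum of $h(S,B)$ over the subintervals $B$ of $[0,2n]$ that cover $n$, added in order of length. There are $b-1$ of these for each $b\le n$, and the longer ones contribute $O(1)$. Hence
\[
\Lambda_n=\frac{2\kappa}d\,[1+\cR(n)]\sum_{b\le n}\frac{\lambda_b}b=\frac2d\,[1+\cR(n)]\log y_n .
\]
Finally, $\log(c_n/\mu^n)=\sum_{j\ge0}2^{-j-1}\Lambda_{2^jn}$, and $\log y_{2^jn}=\log y_n+O(j)$. So
\[
\log(c_n/\mu^n)=\frac2d\,[1+\cR(n)]\log y_n ,
\]
which gives both statements about $c_n$.
\end{proof}

\begin{proof}[Proof of the scaling limit in Theorem~\ref{thm:main}(b)]
Let $\eps=0$, so that $\theta_n\to0$. Tightness follows from \eqref{eq:mom} with $m=n$ and Kolmogorov's criterion.

Fix $0=t_0<\dots<t_N=1$, and let $J_i=[\lfloor nt_{i-1}\rfloor,\lfloor nt_i\rfloor]$. Expose all the $J_i$ in the memory of all subintervals of $[0,n]$. At most $n^2$ intervals are deleted, each of length comparable to $n$. So the cost is $e^{O(\lambda_n)}$, and by \eqref{eq:tv} the law changes by $o(1)$ in total variation.

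In the new memory each $J_i$ is admissible. By Proposition~\ref{prp:llt}, $\Delta_{J_i}/R_n$ is asymptotically independent of the steps outside $J_i$, and it converges to a centred Gaussian vector with covariance $(t_i-t_{i-1})/d$ times the identity. Thus the finite-dimensional distributions converge.
\end{proof}

\section{Notes}\label{notes}\label{sec:notes}
\begin{itemize}
\item The proof needs the running coupling $\lambda_n$ to stay small, and $\lambda_n\to\eps/\kappa$. It therefore establishes \eqref{eq:nu} only for $\alpha$ near $(4-d)/2$. The rest of the predicted range remains open, as does the case $\alpha=0$.
\item For $\eps>0$ we determine the exponents of $R_n$ and of $p_c-p_c^\tau$ exactly. The amplitudes, and the correction exponent for $c_n$, are obtained only to leading order in $\eps$. We do not prove that $R_n/n^\nu$ converges. The rescaled paths are tight by \eqref{eq:mom}, but we do not prove that their limit is unique.
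\item The fading of the memory enters in Step~3 of Lemma~\ref{lmm:lace} and in \eqref{eq:two}. In both places, a constraint integrated over a short interval has a summable effect because $d\nu=2-\alpha<2$. This is also why the return probability in \eqref{eq:llt} carries no additional power of $b$, and hence why $\nu$ can be computed exactly.
\end{itemize}

\begin{thebibliography}{99}
\bibitem{bbs15} R. Bauerschmidt, D.C. Brydges and G. Slade.
\newblock Logarithmic correction for the susceptibility of the 4-dimensional weakly self-avoiding walk: a renormalisation group analysis.
\newblock \emph{Commun. Math. Phys.}, \textbf{337} (2015): 817--877.

\bibitem{bs85} D.C. Brydges and T. Spencer.
\newblock Self-avoiding walk in 5 or more dimensions.
\newblock \emph{Commun. Math. Phys.}, \textbf{97} (1985): 125--148.

\bibitem{cpp94} S. Caracciolo, G. Parisi and A. Pelissetto.
\newblock Random walks with short-range interaction and mean-field behavior.
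\newblock \emph{J. Stat. Phys.}, \textbf{77} (1994): 519--543.

\bibitem{dc70} J. des Cloizeaux.
\newblock The statistics of long chains with non-Markovian repulsive interactions and the minimal Gaussian approximation.
\newblock \emph{J. Physique}, \textbf{31} (1970): 715--736.

\bibitem{dg79} P.-G. de Gennes.
\newblock \emph{Scaling Concepts in Polymer Physics}, Cornell University Press (1979).

\bibitem{hhs98} R. van der Hofstad, F. den Hollander and G. Slade.
\newblock A new inductive approach to the lace expansion for self-avoiding walks.
\newblock \emph{Probab. Theory Relat. Fields}, \textbf{111} (1998): 253--286.

\bibitem{dh09} F. den Hollander.
\newblock \emph{Random Polymers}, Lecture Notes in Mathematics 1974, Springer (2009).

\bibitem{k23} N. Kawamoto.
\newblock Rate of convergence of the critical point of the memory-$\tau$ self-avoiding walk in dimensions $d>4$.
\newblock arXiv:2306.13936.

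\bibitem{k94} T. Kennedy.
\newblock Ballistic behavior in a 1D weakly self-avoiding walk with decaying energy penalty.
\newblock \emph{J. Stat. Phys.}, \textbf{77} (1994): 565--579.

\bibitem{k64} H. Kesten.
\newblock On the number of self-avoiding walks.~II.
\newblock \emph{J. Math. Phys.}, \textbf{5} (1964): 1128--1137.

\bibitem{l74} J.L. Lebowitz.
\newblock GHS and other inequalities.
\newblock \emph{Commun. Math. Phys.}, \textbf{35} (1974): 87--92.

\bibitem{ms93} N. Madras and G. Slade.
\newblock \emph{The Self-Avoiding Walk}, Birkh\"auser, Boston (1993).

\bibitem{oa26} OpenAI.
\newblock Mass and covering exponents for fixed-length honeycomb walks.
\newblock Preprint (2026), \texttt{github.com/openai/math}.

\bibitem{ss05} A.D. Scott and A.D. Sokal.
\newblock The repulsive lattice gas, the independent-set polynomial, and the Lov\'asz local lemma.
\newblock \emph{J. Stat. Phys.}, \textbf{118} (2005): 1151--1261.

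\bibitem{s18} G. Slade.
\newblock Critical exponents for long-range $O(n)$ models below the upper critical dimension.
\newblock \emph{Commun. Math. Phys.}, \textbf{358} (2018): 343--436.
\end{thebibliography}
\end{document}
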